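\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hx}{\hat{x}}
\DeclareMathOperator{\diag}{diag}

\title{Verifiable and computable recovery guarantees\\ at nearly linear sparsity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the computable performance analysis of $\ell_1$ recovery from sparsity $\sqrt m$ to sparsity $m/(\log n)^{O(1)}$, where $m\times n$ is the size of the sensing matrix. We introduce goodness measures that are defined for every matrix and that bound the errors of the Basis Pursuit, the Dantzig selector, and the LASSO estimator. One linear program decides whether such a measure is positive, and one semidefinite program computes it. The measures of Tang and Nehorai can certify sparsity $k$ only if $m>k^2$, whenever $n\ge 2m$. The new measures certify it for explicit matrices, and for structured random matrices, with $k(\log n)^{O(1)}$ rows. With $k^{1+\alpha}(\log n)^{O(1/\alpha)}$ rows, the certified noise amplification is a constant. The proof is a multiscale estimate in which the losses at different scales add instead of multiplying. As a consequence, we obtain in deterministic polynomial time subspaces of $\ell_1^n$ of proportional dimension and polylogarithmic distortion, improving the bound $(\log n)^{O(\log\log\log n)}$ of Guruswami, Lee, and Razborov.
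\end{abstract}

\noindent\textbf{Key words.} compressive sensing, computable error bounds, dispersers, Euclidean sections, explicit sensing matrices, semidefinite programming

\smallskip
\noindent\textbf{AMS subject classifications.} 94A12, 90C05, 90C22, 46B07, 68R10

\section{Introduction}\label{sec:intro}

Compressive sensing rests on the fact that a signal with few significant entries is determined by few linear measurements. A signal $x\in\R^n$ with at most $k$ non-zero entries is observed as
\begin{equation}\label{eq:model}
 y=Ax+w,
\end{equation}
with a sensing matrix $A\in\R^{m\times n}$ and a noise vector $w\in\R^m$. For a Gaussian matrix with $m$ of order $k\log(en/k)$, minimizing the $\ell_1$ norm recovers all such signals stably, with high probability \cite{FR}. This statement concerns the ensemble. It gives no certificate for the particular matrix that has been drawn or built.

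This paper is about error bounds that can be computed from $A$ in polynomial time. Tang and Nehorai \cite{TN} obtained such bounds by measuring the error in the $\ell_\infty$ norm. Their main theorem expresses a goodness measure $\omega$ of the matrix through the fixed point of a function that is evaluated by $n$ convex programs. They also showed that $\omega$ is non-degenerate for subgaussian matrices once $m$ is of order $k^2\log n$. The quadratic dependence on $k$ is inherent in their measure: if $n\ge 2m$ and $k\ge\sqrt m$, then $\omega$ vanishes for every matrix. They pointed out that norms involving many large entries should give better bounds, but that maximizing such norms appears intractable. They left the design of good matrices to future work.

Our contributions are the following. First, we control the $k$ largest entries of a vector by its $\ell_\infty$ norms on a fixed list of subsets of the coordinates, which we call a cover. Each cover yields a goodness measure $\Omega$, defined for all matrices, that bounds the $\ell_\infty$, $\ell_2$, and $\ell_1$ errors of the three algorithms treated in \cite{TN}. The cover with a single set gives back the condition verified there. Second, we show that $\Omega>0$ is decided by a linear program and that $\Omega$ is the value of a semidefinite program. Third, in our main result (Theorem~\ref{thm:main}), we construct in deterministic polynomial time covers, and matrices with unit columns, for which
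\begin{equation}\label{eq:preview1}
 m\le k(\log n)^{O(1)}\qquad\text{and}\qquad \Omega\ge(\log n)^{-O(1)},
\end{equation}
and others for which, with any fixed $\alpha\in(0,1]$,
\begin{equation}\label{eq:preview2}
 m\le C_\alpha k^{1+\alpha}(\log n)^{O(1/\alpha)}\qquad\text{and}\qquad \Omega\ge\sqrt\alpha/7 .
\end{equation}
The number of rows in \eqref{eq:preview1} is optimal up to the logarithmic factor. To our knowledge, no explicit matrices with $k(\log n)^{O(1)}$ rows were previously known to guarantee even noise-free recovery of all $k$-sparse signals by $\ell_1$ minimization.

Earlier work falls into two groups. The first seeks tractable tests for a given matrix. Besides \cite{TN}, it includes the linear programs of Juditsky and Nemirovski \cite{JN} and the semidefinite relaxation of d'Aspremont and El Ghaoui \cite{AE}, whose known guarantees stop at sparsity of order $\sqrt m$. There is evidence that polynomial-time tests cannot go much further for dense Gaussian matrices \cite{DKWB}, and the largest $\ell_2/\ell_1$ ratio on a kernel is hard to approximate in the worst case \cite{Bh}. One should therefore expect that progress needs structured matrices.

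The second group constructs particular matrices. Bourgain et al.\ \cite{BDFKK} gave the first explicit restricted isometries beyond $k=\sqrt m$, and K\"ummerle and Mixon \cite{KM} recently reached $k=m^{2/3-o(1)}$. Adjacency matrices of explicit expanders need $k^{1+\alpha}(\log n)^{O(1/\alpha)}$ or $k2^{(\log\log n)^{O(1)}}$ rows, and their analysis rests on an estimate in the $\ell_1$ norm \cite{BGIKS,GUV,dC}. The work closest to ours is that of Guruswami, Lee, and Razborov \cite{GLR}, who constructed subspaces of $\ell_1^n$ of codimension $\eta n$ and distortion $(\eta^{-1}\log\log n)^{O(\log\log n)}$. Corollary~\ref{cor:sections} lowers this to $\eta^{-1/2}(\log n)^{O(1)}$.

Several of our ingredients are borrowed. The certificates $e_i-A^T\lambda$ come from \cite{JN,TN}. Stacking incoherent blocks along bipartite graphs at several scales is the architecture of \cite{GLR}, which goes back to Tanner \cite{Tanner}; a dual form appears in \cite{In07}. Composing a disperser with a small inner object is Indyk's method for building selectors \cite{In02}; see also \cite{EZ}. The graphs we use are those of \cite{TUZ,GUV}. What is new is the measure $\Omega$ and the estimate in Theorem~\ref{thm:cover}. The analysis of \cite{GLR} passes from each scale to the next and loses a factor at every step. Ours compares every scale directly with the $\ell_1$ norm.

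Section~\ref{sec:model} fixes the notation and recalls the recovery algorithms. Section~\ref{sec:bounds} defines $\Omega$ and derives the error bounds. Section~\ref{sec:computation} treats verification, computation, and the choice of a cover. Section~\ref{sec:matrices} proves \eqref{eq:preview1} and \eqref{eq:preview2}. Section~\ref{sec:comparison} compares these results with existing ones, and Section~\ref{sec:conclusions} concludes. Deferred proofs are in the Appendix.

\section{Notation, Signal Model, and $\ell_1$ Recovery Algorithms}\label{sec:model}

Throughout, $n\ge4$, $1\le k\le n$, $[n]=\{1,\dots,n\}$, and $L=\lceil\log_2n\rceil\ge2$. For a vector $z$, we write $|z|$ for the vector of absolute values and $z_1^*\ge z_2^*\ge\cdots$ for these values in non-increasing order. We put
\[
 \|z\|_{k,1}=\sum_{t\le k}z_t^*,\qquad
 \|z\|_{k,2}=\Big(\sum_{t\le k}(z_t^*)^2\Big)^{1/2},\qquad
 \sigma_k(z)=\|z\|_1-\|z\|_{k,1}.
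\]
Thus $z$ is $k$-sparse exactly when $\sigma_k(z)=0$. We have $\|z\|_{k,1}\le\sqrt k\|z\|_{k,2}$ and
\begin{equation}\label{eq:tail}
 \|z\|_2^2-\|z\|_{k,2}^2\le z_k^*\,\sigma_k(z)\le\frac{\|z\|_{k,1}\,\sigma_k(z)}{k}\le\frac{\|z\|_1^2}{4k}.
\end{equation}
The restriction of $z$ to $B\subseteq[n]$ is $z_B$, with $\|z_\emptyset\|_\infty=0$. The symbols $e_i$, $\one$, and $\one_B$ stand for a standard basis vector, the all-ones vector, and the indicator of $B$. Inequalities between vectors are entrywise, and $\preceq$ is the semidefinite order.

We estimate $x$ in \eqref{eq:model} by any minimizer $\hx$ of one of the following programs \cite{CDS,CT,Ti}:
\begin{align}
 &\text{Basis Pursuit:}&&\min_z\ \|z\|_1\quad\text{s.t.}\quad\|y-Az\|_2\le\varepsilon,\label{eq:bp}\\
 &\text{Dantzig selector:}&&\min_z\ \|z\|_1\quad\text{s.t.}\quad\|A^T(y-Az)\|_\infty\le\mu,\label{eq:ds}\\
 &\text{LASSO:}&&\min_z\ \tfrac12\|y-Az\|_2^2+\mu\|z\|_1.\label{eq:lasso}
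\end{align}
Here $\varepsilon\ge0$ and $\mu>0$. In the three cases we assume, respectively,
\begin{equation}\label{eq:noise}
 \|w\|_2\le\varepsilon,\qquad \|A^Tw\|_\infty\le\mu,\qquad
 \|A^Tw\|_\infty\le\kappa\mu\ \text{ with }\kappa\in(0,1).
\end{equation}

For Euclidean noise, the measure of \cite{TN} is
\[
 \omega_2(A,s)=\min\Big\{\frac{\|Az\|_2}{\|z\|_\infty}:\ z\ne0,\ \|z\|_1\le s\|z\|_\infty\Big\},\qquad s\ge1,
\]
and sparsity $k$ corresponds to $s\ge 2k$. This measure, like the others in \cite{TN}, is positive exactly when $s<s_*$, where
\begin{equation}\label{eq:sstar}
 \frac1{s_*}=\max\{\|z\|_\infty:Az=0,\ \|z\|_1\le1\}=\max_i\min_\lambda\|e_i-A^T\lambda\|_\infty .
\end{equation}
The second equality is linear programming duality.

\section{Performance Bounds on the Largest Entries of the Recovery Errors}\label{sec:bounds}

We use $\|\cdot\|_{k,2}$ as the performance criterion. The starting point is a standard property of the error vector \cite{BRT,FR,TN}, proved for completeness in Appendix~\ref{app:cone}.

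\begin{proposition}\label{pro:cone}
Assume \eqref{eq:noise} and let $h=\hx-x$. Put $c=2$ for \eqref{eq:bp} and \eqref{eq:ds}, and $c=2/(1-\kappa)$ for \eqref{eq:lasso}. Then, for every $x\in\R^n$,
\[
 \|h\|_1\le c\big(\|h\|_{k,1}+\sigma_k(x)\big).
\]
\end{proposition}

For sparse signals, the criterion therefore controls the usual norms.

\begin{corollary}\label{cor:norms}
If in addition $x$ is $k$-sparse, then
\[
 \|h\|_\infty\le\|h\|_{k,2},\qquad \|h\|_2\le\sqrt c\,\|h\|_{k,2},\qquad \|h\|_1\le c\sqrt k\,\|h\|_{k,2}.
\]
\end{corollary}

\begin{proof}
Only the second inequality needs an argument. It follows from \eqref{eq:tail}, since $h_k^*\sigma_k(h)\le(c-1)h_k^*\|h\|_{k,1}\le(c-1)\|h\|_{k,2}^2$.
\end{proof}

The next definition describes when local $\ell_\infty$ bounds imply a bound on $\|\cdot\|_{k,2}$. Each local bound has two parts. One will come from the noise and is summed in squares. The other will come from the remaining coordinates and is summed linearly.

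\begin{definition}\label{def:cover}
A \emph{$k$-cover} is a list $\cB=(B_b,p_b,q_b)_{b\in[N]}$ of sets $B_b\subseteq[n]$ and positive rational weights $p_b,q_b$ with the following property. If $z\in\R^n$ and $u,v\in\R_+^N$ satisfy $\|z_{B_b}\|_\infty\le u_b+v_b$ for all $b$, then
\begin{equation}\label{eq:cover}
 \|z\|_{k,2}\le\Big(\sum_bp_bu_b^2\Big)^{1/2}+\frac1{\sqrt k}\sum_bq_bv_b .
\end{equation}
\end{definition}

The list $\cB_0$ with the single member $([n],k,k)$ is a $k$-cover, which we call trivial. The definition does not involve a matrix, so a cover is constructed once and can then be applied to any $A$.

\begin{definition}\label{def:Omega}
Let $\cB$ be a $k$-cover, $A\in\R^{m\times n}$, and $c\ge2$. The measure $\Omega_\cB(A,c)$ is the supremum of $\gamma-c\beta$ over scalars $\gamma,\beta\ge0$, vectors $\lambda_{b,i}\in\R^m$ and $\nu_b\in\R_+^n$, and $m\times m$ matrices $W_b\succeq0$ such that
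\begin{align}
 |\gamma e_i-A^T\lambda_{b,i}|&\le\nu_b\quad(b\in[N],\ i\in B_b),&\sum_bq_b\nu_b&\le\beta\one,\label{eq:lin}\\
 \lambda_{b,i}\lambda_{b,i}^T&\preceq W_b\quad(b\in[N],\ i\in B_b),&\sum_bp_bW_b&\preceq I.\label{eq:psd}
\end{align}
\end{definition}

The zero point is feasible, so $\Omega_\cB(A,c)\ge0$. Every feasible point certifies a robust null space property in the sense of \cite[Chapter 4]{FR}.

\begin{lemma}\label{lem:nsp}
For every feasible point in Definition~\ref{def:Omega} and every $z\in\R^n$,
\begin{equation}\label{eq:nsp}
 \gamma\|z\|_{k,2}\le\|Az\|_2+\frac{\beta}{\sqrt k}\|z\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
Put $u_b=(z^TA^TW_bAz)^{1/2}$ and $v_b=\nu_b^T|z|$. For $i\in B_b$,
\[
 \gamma|z_i|\le|\lambda_{b,i}^TAz|+|(\gamma e_i-A^T\lambda_{b,i})^Tz|\le u_b+v_b .
\]
Moreover, $\sum_bp_bu_b^2\le\|Az\|_2^2$ and $\sum_bq_bv_b\le\beta\|z\|_1$. Now apply \eqref{eq:cover} to $\gamma z$.
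\end{proof}

The error bounds follow by the usual arguments of \cite{BRT,FR}.

\begin{theorem}\label{thm:error}
In the setting of Proposition~\ref{pro:cone}, let $\cB$ be a $k$-cover and suppose that $\Omega=\Omega_\cB(A,c)>0$. If $x$ is $k$-sparse, then
\begin{equation}\label{eq:errors}
 \|h\|_{k,2}\le\frac{2\varepsilon}{\Omega},\qquad
 \|h\|_{k,2}\le\frac{4\sqrt k\,\mu}{\Omega^2},\qquad
 \|h\|_{k,2}\le\frac{2(1+\kappa)}{1-\kappa}\,\frac{\sqrt k\,\mu}{\Omega^2}
\end{equation}
for \eqref{eq:bp}, \eqref{eq:ds}, and \eqref{eq:lasso}, respectively. For arbitrary $x\in\R^n$ and any feasible point with $\gamma>2\beta$, the Basis Pursuit satisfies
\begin{equation}\label{eq:stable}
 \|h\|_2\le\frac{4\varepsilon}{\gamma-2\beta}+\frac{\gamma+2\beta}{\gamma-2\beta}\,\frac{\sigma_k(x)}{\sqrt k}.
\end{equation}
\end{theorem}

\begin{proof}
Let $x$ be $k$-sparse. Insert $\|h\|_1\le c\sqrt k\|h\|_{k,2}$ in \eqref{eq:nsp} and take the supremum over feasible points. This gives
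\begin{equation}\label{eq:re}
 \Omega\,\|h\|_{k,2}\le\|Ah\|_2 .
\end{equation}
For \eqref{eq:bp} we have $\|Ah\|_2\le2\varepsilon$. For the other two programs $\|A^T(y-A\hx)\|_\infty\le\mu$, by feasibility in \eqref{eq:ds} and by optimality in \eqref{eq:lasso}. Hence $\|A^TAh\|_\infty$ is at most $2\mu$ and $(1+\kappa)\mu$, respectively. The last two bounds in \eqref{eq:errors} now follow from
\[
 \Omega^2\|h\|_{k,2}^2\le\|h\|_1\|A^TAh\|_\infty\le c\sqrt k\,\|h\|_{k,2}\,\|A^TAh\|_\infty .
\]

For arbitrary $x$, put $\sigma=\sigma_k(x)/\sqrt k$. Proposition~\ref{pro:cone} gives $\|h\|_1/\sqrt k\le2\|h\|_{k,2}+2\sigma$. Thus \eqref{eq:nsp} yields $(\gamma-2\beta)\|h\|_{k,2}\le2\varepsilon+2\beta\sigma$, and \eqref{eq:tail} yields $\|h\|_2\le2\|h\|_{k,2}+\sigma$. Together they give \eqref{eq:stable}.
\end{proof}

Inequality \eqref{eq:re} also holds with $\omega_2(A,ck)/\sqrt k$ in place of $\Omega$, so one may use the larger of the two numbers in \eqref{eq:errors}. With this replacement, the first bound and Corollary~\ref{cor:norms} reproduce the $\ell_2$ bound of \cite{TN} for the Basis Pursuit.

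\section{Verification and Computation of $\Omega_\cB$}\label{sec:computation}

We first decide whether the measure is positive, then compute it, and finally describe the covers that make it stronger than $\omega_2$.

\subsection{Verification of $\Omega_\cB>0$}

Positivity does not depend on the semidefinite constraints. Consider the linear program
\begin{equation}\label{eq:lp}
 \beta_\cB(A)=\min\{\beta:\ \text{\eqref{eq:lin} holds with }\gamma=1\text{ for some }\lambda_{b,i}\in\R^m,\ \nu_b\in\R^n_+\}.
\end{equation}
Its value depends only on the row space of $A$. The second part of the next proposition is the square-root barrier, proved by the rank argument of \cite{JN}.

\begin{proposition}\label{pro:verify}
We have $\Omega_\cB(A,c)>0$ if and only if $\beta_\cB(A)<1/c$. For the trivial cover, $\beta_{\cB_0}(A)=k/s_*$, so this condition is equivalent to $\omega_2(A,ck)>0$. If $n\ge2m$, then $s_*\le2\sqrt m$, and the latter condition forces $m>k^2$.
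\end{proposition}

\begin{proof}
If a feasible point has $\gamma>c\beta$, divide \eqref{eq:lin} by $\gamma$. Conversely, multiply a solution of \eqref{eq:lp} by a number $\gamma>0$ so small that \eqref{eq:psd} holds with every $W_b$ equal to $I/\sum_{b'}p_{b'}$. The formula for $\beta_{\cB_0}$ is \eqref{eq:sstar}.

By \eqref{eq:sstar}, there is a matrix $\Lambda$ such that all entries of $I-A^T\Lambda$ have modulus at most $1/s_*$. The leading $2m\times2m$ block $E$ of this matrix is the identity minus a matrix of rank at most $m$. It fixes a subspace of dimension $m$ pointwise, so $m\le\|E\|_F^2\le4m^2/s_*^2$. Finally, $ck<s_*\le2\sqrt m$ implies $k^2<m$.
\end{proof}

\subsection{Computation of $\Omega_\cB$}

By the Schur complement, $\lambda\lambda^T\preceq W$ is equivalent to
\[
 \begin{pmatrix}W&\lambda\\ \lambda^T&1\end{pmatrix}\succeq0 .
\]
Definition~\ref{def:Omega} is therefore a single semidefinite program of size polynomial in $m$, $n$, and $N$. The following theorem is proved in Appendix~\ref{app:properties}.

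\begin{theorem}\label{thm:properties}
Let $\cB$ be a $k$-cover and $c\ge2$.
\begin{enumerate}
\item The supremum defining $\Omega_\cB(A,c)$ is attained. For rational $A$, $c$, and $\eta>0$, a feasible point of value at least $\Omega_\cB(A,c)-\eta$ can be found in time polynomial in the bit length of $(A,\cB,c,\eta)$.
\item For the trivial cover and every $s>ck$,
\[
 (1-ck/s)\,\omega_2(A,s)\le\sqrt k\,\Omega_{\cB_0}(A,c)\le\omega_2(A,ck).
\]
\item The $\ell_1$-constrained minimal singular value of \cite{TNcmsv} satisfies
\[
 \min\Big\{\frac{\|Az\|_2}{\|z\|_2}:\ z\neq0,\ \|z\|_1^2\le k\|z\|_2^2\Big\}\ge\frac12\,\Omega_\cB(A,2).
\]
\item The measure is unchanged if $A$ is multiplied on the left by an orthogonal matrix, and it does not decrease if rows are appended to $A$.
\item If every column of $A-A'$ has Euclidean norm at most $\eta$, then
\[
 |\Omega_\cB(A,c)-\Omega_\cB(A',c)|\le c\eta\sum_bq_bp_b^{-1/2}.
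\]
\end{enumerate}
\end{theorem}

\subsection{Multiscale Covers}

To bound $z_t^*$, we use many sets, chosen so that the $t$ largest entries of $z$ must meet a large number of them. Different ranges of $t$ call for different families of sets.

\begin{definition}\label{def:layers}
A \emph{layered system of order $k$} consists of integers $1=t_0<t_1<\dots<t_r=k+1$ and sets $B_b\subseteq[n]$ whose labels $b$ are partitioned into layers $\cL_1,\dots,\cL_r$. For each $j\in[r]$, there are an integer $D_j$ and a rational $g_j>0$ such that
\begin{enumerate}
\item[(a)] every $i\in[n]$ belongs to $B_b$ for exactly $D_j$ labels $b\in\cL_j$;
\item[(b)] every $S\subseteq[n]$ with $t_{j-1}\le|S|<t_j$ meets $B_b$ for at least $g_j|S|$ labels $b\in\cL_j$.
\end{enumerate}
We write $N_j=|\cL_j|$, $\theta_j=D_j/g_j$, and $\tau_j=\big\lceil\sqrt{k/t_{j-1}}\,\big\rceil$.
\end{definition}

Conditions (a) and (b) imply $\theta_j\ge1$, and $t_{j-1}\le k$ implies $\tau_j^2\le4k/t_{j-1}$. The next theorem is our central estimate. Its proof is in Appendix~\ref{app:cover}.

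\begin{theorem}\label{thm:cover}
A layered system of order $k$ is a $k$-cover when it is given the weights
\begin{equation}\label{eq:weights}
 p_b=\frac2{g_j},\qquad q_b=\frac{3\tau_j}{g_j}\qquad(b\in\cL_j).
\end{equation}
\end{theorem}

\section{Behavior of $\Omega_\cB$ for Explicit and Random Matrices}\label{sec:matrices}

We attach an incoherent block of rows to each set of a layered system. Up to logarithmic factors, the layer for entries of rank near $t$ will have $t$ sets, and each of its blocks will need coherence $\sqrt{t/k}$, hence $k/t$ rows. Every layer thus costs about $k$ rows.

Call a matrix $\Phi\in\{\pm M^{-1/2}\}^{M\times n}$ \emph{$\delta$-incoherent} if the inner products of its distinct columns have modulus at most $\delta$. The following lemma is standard, and a proof is included in Appendix~\ref{app:incoherent}.

\begin{lemma}\label{lem:incoherent}
Let $\delta\in(0,1]$ be rational and $M\ge8L/\delta^2$. A $\delta$-incoherent $M\times n$ matrix can be constructed deterministically in time polynomial in $M$, $n$, and the bit length of $\delta$. A matrix with independent uniform signs is $\delta$-incoherent with probability at least $1-n^{-2}$.
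\end{lemma}

Given a layered system with the weights \eqref{eq:weights} and an integer $c\ge2$, put
\[
 P=2\sum_{j=1}^r\theta_j,\qquad \delta_j=\frac1{6cr\theta_j\tau_j},\qquad M_j=\big\lceil8L/\delta_j^2\big\rceil .
\]
For each $b\in\cL_j$, take a $\delta_j$-incoherent $M_j\times n$ matrix $\Phi_b$. Let $A$ be obtained by stacking the blocks
\begin{equation}\label{eq:blocks}
 A_b=\sqrt{p_b/P}\;\Phi_b\diag(\one_{B_b}).
\end{equation}

\begin{proposition}\label{pro:matrix}
The matrix $A$ has unit columns, and its number of rows satisfies
\begin{equation}\label{eq:rows}
 m\le1296\,c^2r^2kL\sum_{j=1}^r\frac{\theta_j^2N_j}{t_{j-1}} .
\end{equation}
Definition~\ref{def:Omega} has a feasible point with $\gamma=P^{-1/2}$ and $\beta=\gamma/(2c)$. In particular,
\begin{equation}\label{eq:lower}
 \Omega_\cB(A,c)\ge\frac\gamma2=\Big(8\sum_{j=1}^r\theta_j\Big)^{-1/2}.
\end{equation}
\end{proposition}

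\begin{proof}
By (a), every column has squared norm $\sum_jD_j(2/g_j)/P=1$. Since
\[
 M_j\le9L\delta_j^{-2}=324\,c^2r^2\theta_j^2\tau_j^2L\le1296\,c^2r^2\theta_j^2Lk/t_{j-1}
\]
and $m=\sum_jN_jM_j$, we obtain \eqref{eq:rows}.

Let $\Pi_b$ be the coordinate projection of $\R^m$ onto the rows of block $b$. For $b\in\cL_j$ and $i\in B_b$, let $\lambda_{b,i}$ equal $p_b^{-1/2}\Phi_be_i$ on these rows and zero elsewhere. Set
\[
 W_b=p_b^{-1}\Pi_b,\qquad \nu_b=\gamma\delta_j\one_{B_b}.
\]
The constraints \eqref{eq:psd} hold because $\|\Phi_be_i\|_2=1$ and $\sum_b\Pi_b=I$. Next,
\[
 A^T\lambda_{b,i}=\gamma\diag(\one_{B_b})\Phi_b^T\Phi_be_i .
\]
This vector equals $\gamma$ at $i$, has modulus at most $\gamma\delta_j$ elsewhere on $B_b$, and vanishes outside $B_b$. This proves the first constraint in \eqref{eq:lin}. For the second, (a) gives
\[
 \sum_bq_b\nu_b=\gamma\sum_{j=1}^r\frac{3\tau_j}{g_j}\,\delta_jD_j\,\one=\frac{\gamma}{2c}\,\one.\qedhere
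\]
\end{proof}

It remains to supply layered systems. We use two published constructions. Part 1 below is the disperser of Ta-Shma, Umans, and Zuckerman \cite[Theorem 1.4]{TUZ}, with error $1/2$ and with its polynomial factors absorbed into one exponent. Part 2 is the expander of Guruswami, Umans, and Vadhan \cite[Theorem 1.3]{GUV}, also with error $1/2$.

\begin{theorem}[\cite{TUZ,GUV}]\label{thm:graphs}
The following bipartite graphs can be constructed deterministically in time polynomial in $n$.
\begin{enumerate}
\item For every power of two $K\le2^L$, a graph with $2^L$ left vertices, left degree at most $L^{C_0}$, and $N\ge K/L^{C_0}$ right vertices, in which every set of $K$ left vertices has at least $N/2$ neighbors. Here $C_0$ is an absolute constant.
\item For fixed $a>0$ and every integer $1\le K\le n$, a graph with $n$ left vertices, left degree $D\le C(a)L^{2+2/a}$, and at most $D^2K^{1+a}$ right vertices, in which every set $S$ of at most $K$ left vertices has at least $D|S|/2$ neighbors.
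\end{enumerate}
\end{theorem}

We can now state the main result.

\begin{theorem}\label{thm:main}
Let $n\ge4$ and $1\le k\le n$, and let $c\ge2$ be an integer. In each of the following two cases, a deterministic algorithm with running time polynomial in $n$ and $c$ produces a $k$-cover $\cB$, independent of $c$, and a matrix $A\in\R^{m\times n}$ with unit columns and the stated properties.
\begin{enumerate}
\item With an absolute constant $C$,
\[
 m\le c^2kL^{C},\qquad\Omega_\cB(A,c)\ge L^{-C}.
\]
\item For any fixed $\alpha\in(0,1]$, with a constant $C_\alpha$ depending only on $\alpha$,
\[
 m\le C_\alpha c^2k^{1+\alpha}L^{5+8/\alpha},\qquad\Omega_\cB(A,c)\ge\sqrt\alpha/7 .
\]
\end{enumerate}
In both cases the lower bound is witnessed by a feasible point with $\beta=\gamma/(2c)$. If the signs of the non-zero entries of $A$ are replaced by independent uniform signs, the same bounds hold with probability at least $1-m/n^2$.
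\end{theorem}

\begin{proof}
We turn a bipartite graph into a layer as follows. Keep its first $n$ left vertices, and let the sets $B_b$ be the neighborhoods of its right vertices. Let $D_j$ be the largest number of these sets that contain any one index. Add every index to further sets of the layer until it lies in exactly $D_j$ of them. Then (a) holds, $D_j$ is at most the left degree, and no set has become smaller. We apply Proposition~\ref{pro:matrix}, with blocks from Lemma~\ref{lem:incoherent}, to two systems obtained in this way.

\emph{Case 1.} Let $r=\lfloor\log_2k\rfloor+1\le2L$, let $t_j=2^j$ for $j<r$, and let $t_r=k+1$. Then $t_j\le2t_{j-1}$ for all $j$. Build layer $j$ from part 1 of Theorem~\ref{thm:graphs} with $K=t_{j-1}$. Every $S$ with $t_{j-1}\le|S|<t_j$ meets at least $N_j/2$ of its sets, so (b) holds with
\[
 g_j=\frac{N_j}{4t_{j-1}}\ge\frac1{4L^{C_0}} .
\]
Consequently,
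\[
 \theta_j\le4L^{2C_0},\qquad\frac{\theta_j^2N_j}{t_{j-1}}=\frac{4D_j^2}{g_j}\le16L^{3C_0}.
\]
Now \eqref{eq:rows} gives $m=O(c^2kL^{3C_0+4})$, and \eqref{eq:lower} gives $\Omega_\cB(A,c)\ge\frac18L^{-C_0-1/2}$. Since $L\ge2$, the numerical factors can be absorbed into the exponent.

\emph{Case 2.} Let $R=\lceil2/\alpha\rceil\le3/\alpha$ and $T=\lceil(k+1)^{1/R}\rceil$. Then
\[
 2\le T\le2(2k)^{\alpha/2}\le3k^{\alpha/2}.
\]
Let $r\le R$ be the least integer with $T^r\ge k+1$, let $t_j=T^j$ for $j<r$, and let $t_r=k+1$. Build layer $j$ from part 2 of Theorem~\ref{thm:graphs} with $a=\alpha/2$ and $K=t_j-1$. If this graph has degree $D$, then (b) holds with $g_j=D/2$, so $\theta_j\le2$. Since $K\le\min(Tt_{j-1},k)$,
\[
 \frac{N_j}{t_{j-1}}\le D^2\,T\,k^{\alpha/2}\le3\,C(\alpha/2)^2L^{4+8/\alpha}k^\alpha .
\]
The bound on $m$ follows from \eqref{eq:rows}. By \eqref{eq:lower}, $\Omega_\cB(A,c)\ge(16r)^{-1/2}\ge\sqrt{\alpha/48}>\sqrt\alpha/7$.

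Finally, there are at most $m$ blocks, so the statement about random signs follows from Lemma~\ref{lem:incoherent} and a union bound.
\end{proof}

The entries of $A$ are signed square roots of rational numbers, and the algorithm outputs them in this form. Part 5 of Theorem~\ref{thm:properties} shows that they may be rounded. It also shows that the same test certifies every matrix within an inverse polynomial distance of $A$. Taking $c=2$ and $\beta=\gamma/4$ in \eqref{eq:stable} gives the following guarantee.

\begin{corollary}\label{cor:recovery}
For the matrices of Theorem~\ref{thm:main} with $c=2$, for every $x\in\R^n$, and for every $w$ with $\|w\|_2\le\varepsilon$, the Basis Pursuit satisfies
\[
 \|\hx-x\|_2\le\frac{3\,\sigma_k(x)}{\sqrt k}+\Gamma\varepsilon,
\]
where $\Gamma=4L^C$ in case 1 and $\Gamma=28/\sqrt\alpha$ in case 2.
\end{corollary}

The kernels of these matrices are nearly Euclidean sections of $\ell_1^n$.

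\begin{corollary}\label{cor:sections}
For every $1\le m\le n$, one can construct in deterministic polynomial time a matrix with $n$ columns, at most $m$ rows, and entries in $\{0,\pm1\}$, such that every $z$ in its kernel satisfies
\[
 \|z\|_2\le\frac{3L^{C/2}}{\sqrt m}\,\|z\|_1 .
\]
\end{corollary}

\begin{proof}
Let $k=\lfloor m/(4L^C)\rfloor$. If $k=0$, the inequality holds on all of $\R^n$. Otherwise $k\ge m/(8L^C)$. Take the matrix of case 1 with $c=2$, and rescale its rows to have entries in $\{0,\pm1\}$. On its kernel, \eqref{eq:nsp} gives $\|z\|_{k,2}\le\|z\|_1/(4\sqrt k)$. Then \eqref{eq:tail} gives $\|z\|_2\le\|z\|_1/\sqrt k$.
\end{proof}

By the theorems of Kashin \cite{Ka} and of Garnaev and Gluskin \cite{GG}, the best factor attainable by any subspace of codimension $m<n$ has order $\min\{1,\sqrt{\ln(en/m)/m}\}$. Corollary~\ref{cor:sections} attains it explicitly, for all $m$, up to a power of $\log n$. For $m=\eta n$, the distortion $\sqrt n\max\|z\|_2/\|z\|_1$ of the kernel is at most $3\eta^{-1/2}L^{C/2}$.

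\section{Comparison with Existing Guarantees}\label{sec:comparison}

Table~\ref{tbl:compare} lists guarantees that are either computable or proved for explicit matrices. The label $\ell_2/\ell_1$ denotes the noise-free bound $\|h\|_2=O(\sigma_k(x)/\sqrt k)$, and $\ell_1/\ell_1$ denotes the bound $\|h\|_1=O(\sigma_k(x))$. Noise factors refer to matrices with unit columns.

\begin{table}[ht]
\caption{Computable or explicit guarantees for the Basis Pursuit at sparsity $k$.}\label{tbl:compare}
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|l|}
\hline
Method & Size & Guarantee\\
\hline\hline
Measure $\omega$ \cite{TN} & needs $m>k^2$ if $n\ge2m$ & computable $\ell_\infty$ bound\\
\hline
Explicit RIP \cite{KM} & $m=k^{3/2+o(1)}$, $n=m^{1+o(1)}$ & $\ell_2/\ell_1$, constant noise factor\\
\hline
Expanders \cite{BGIKS,GUV} & $m=k^{1+\alpha}(\log n)^{O(1/\alpha)}$ & $\ell_1/\ell_1$\\
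 & or $m=k2^{(\log\log n)^{O(1)}}$ & \\
\hline
Expander codes \cite{GLR} & $k=n\big(\frac nm\log\log n\big)^{-O(\log\log n)}$ & $\ell_2/\ell_1$\\
\hline
Theorem~\ref{thm:main}, case 1 & $m=k(\log n)^{O(1)}$ & $\ell_2/\ell_1$, polylogarithmic noise factor\\
\hline
Theorem~\ref{thm:main}, case 2 & $m=k^{1+\alpha}(\log n)^{O(1/\alpha)}$ & $\ell_2/\ell_1$, constant noise factor\\
\hline
\end{tabular}
\end{table}

For a direct comparison with \cite{TN}, fix $\alpha<1$ and let $n=k^3$. The matrices of case 2 then have $m\le k^{1+\alpha+o(1)}$ rows. For large $k$, all the measures of \cite{TN} vanish at $s=2k$ on every matrix of this size, by Proposition~\ref{pro:verify}. The measure $\Omega_\cB$ certifies that the Basis Pursuit has error $\|\hx-x\|_\infty\le14\varepsilon/\sqrt\alpha$ for all $k$-sparse $x$.

The results have limitations. The measure depends on how the columns are labeled relative to the cover, and we claim no improvement for dense Gaussian matrices. We prove only lower bounds on $\|Az\|_2$, which is all that the recovery bounds use. Thus we do not improve the exponent of \cite{KM} for the two-sided restricted isometry property (RIP). We also do not reach constant distortion in Corollary~\ref{cor:sections}. Finally, the constants are large and the gain is asymptotic, so we report no numerical experiments.

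\section{Conclusions}\label{sec:conclusions}

We replaced the single $\ell_\infty$ norm of \cite{TN} by $\ell_\infty$ norms on the sets of a multiscale cover. The resulting goodness measures remain verifiable by linear programming and computable by semidefinite programming. They certify stable recovery with a number of measurements that is optimal up to logarithmic factors, and matrices achieving this can be constructed deterministically. Two questions remain open. One is whether a computable measure can certify a constant noise factor with $k(\log n)^{O(1)}$ rows. The other is whether a good cover can be computed from the matrix itself.

\section{Appendix: Proofs}

\subsection{Proof of Proposition~\ref{pro:cone}}\label{app:cone}

For \eqref{eq:bp} and \eqref{eq:ds}, the signal $x$ is feasible, so $\|\hx\|_1\le\|x\|_1$. For \eqref{eq:lasso}, comparing the objective at $\hx$ and at $x$ gives
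\[
 \mu\|\hx\|_1-\mu\|x\|_1\le\tfrac12\|w\|_2^2-\tfrac12\|w-Ah\|_2^2\le w^TAh\le\kappa\mu\|h\|_1 .
\]
Thus $\|\hx\|_1\le\|x\|_1+\kappa\|h\|_1$ in all cases, with $\kappa=0$ in the first two. Let $S$ index the $k$ largest entries of $|x|$. Then
\[
 \|\hx\|_1\ge\|x_S\|_1-\|h_S\|_1+\|h_{S^c}\|_1-\|x_{S^c}\|_1
 \ge\|x\|_1-2\sigma_k(x)+\|h\|_1-2\|h\|_{k,1}.
\]
Hence $(1-\kappa)\|h\|_1\le2\|h\|_{k,1}+2\sigma_k(x)$. \qed

\subsection{Proof of Theorem~\ref{thm:properties}}\label{app:properties}

\begin{enumerate}
\item Apply \eqref{eq:nsp} to a unit vector with $k$ equal non-zero entries. This gives $\gamma-\beta\le\|A\|$, where $\|A\|$ is the spectral norm. A feasible point of non-negative value has $\beta\le\gamma/2$, and so $\gamma\le2\|A\|$. We may therefore add the constraints $\gamma,\beta\le G$, where $G=2+2\sum_{i,j}|A_{ij}|$, without changing the supremum. The feasible set is then compact, because
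\[
 \nu_b\le(G/q_b)\one,\qquad W_b\preceq I/p_b,\qquad\|\lambda_{b,i}\|_2^2\le1/p_b .
\]
So the supremum is attained.

Let $p=\sum_bp_b$ and $q=\sum_bq_b$. The point
\[
 \gamma=\frac1{4+4q},\qquad\beta=1,\qquad\lambda_{b,i}=0,\qquad\nu_b=2\gamma\one,\qquad W_b=\frac{I}{2p}
\]
satisfies every constraint strictly, with slack of polynomial bit length. Hence the feasible set lies between two balls around this point whose radii have polynomial bit length. Membership of a rational point is decidable in polynomial time by Gaussian elimination. The ellipsoid method therefore solves the weak optimization problem in polynomial time \cite[Chapter 4]{GLS}. Moving its output slightly toward the center gives an exactly feasible point of the required value.

\item For the trivial cover, a feasible point has $\|\lambda_{1,i}\|_2\le k^{-1/2}$ and $\nu_1\le(\beta/k)\one$. Therefore
\[
 \gamma\|z\|_\infty\le k^{-1/2}\|Az\|_2+(\beta/k)\|z\|_1 .
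\]
Restricting to $\|z\|_1\le ck\|z\|_\infty$ proves the upper bound.

For the lower bound, let $\omega=\omega_2(A,s)$. For all $z$ and $i$,
\[
 \omega z_i\le\|Az\|_2+(\omega/s)\|z\|_1 .
\]
Indeed, the first term suffices if $\|z\|_1\le s\|z\|_\infty$, and the second suffices otherwise. The right side is the support function of the compact convex set
\[
 \{A^T\lambda+\xi:\ \|\lambda\|_2\le1,\ \|\xi\|_\infty\le\omega/s\},
\]
so this set contains $\omega e_i$. Choose $\lambda_i$ with $\|\lambda_i\|_2\le1$ and $\|\omega e_i-A^T\lambda_i\|_\infty\le\omega/s$. Then
\[
 \gamma=\frac{\omega}{\sqrt k},\qquad\beta=\frac{k\gamma}{s},\qquad\lambda_{1,i}=\frac{\lambda_i}{\sqrt k},\qquad\nu_1=\frac\gamma s\one,\qquad W_1=\frac Ik
\]
is feasible and has value $(1-ck/s)\omega/\sqrt k$.

\item If $\|z\|_1\le\sqrt k\|z\|_2$, then \eqref{eq:tail} gives $\|z\|_{k,2}\ge\|z\|_2/2$. By \eqref{eq:nsp}, $(\gamma/2-\beta)\|z\|_2\le\|Az\|_2$ for every feasible point.

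\item For an orthogonal $U$, replace $\lambda_{b,i}$ and $W_b$ by $U\lambda_{b,i}$ and $UW_bU^T$. For appended rows, pad $\lambda_{b,i}$ and $W_b$ with zeros.

\item Since $\|\lambda_{b,i}\|_2\le p_b^{-1/2}$, we have $|(A-A')^T\lambda_{b,i}|\le\eta p_b^{-1/2}\one$. A feasible point for $A$ thus becomes feasible for $A'$ when $\eta p_b^{-1/2}\one$ is added to each $\nu_b$ and $\eta\sum_bq_bp_b^{-1/2}$ is added to $\beta$. Exchanging $A$ and $A'$ completes the proof. \qed
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:cover}}\label{app:cover}

Let $z$, $u$, and $v$ be as in Definition~\ref{def:cover}. For each layer put
\[
 U_j=\sum_{b\in\cL_j}u_b^2,\qquad V_j=\sum_{b\in\cL_j}v_b .
\]
For real $\xi>0$, let $f_j(\xi)$ be the $\lceil\xi\rceil$th largest of the numbers $(u_b)_{b\in\cL_j}$, with $f_j(\xi)=0$ for $\xi>N_j$. The function $f_j$ is non-negative and non-increasing, and $\int_0^\infty f_j^2=U_j$.

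Fix $j$ and an integer $t$ with $t_{j-1}\le t<t_j$. Apply (b) to the set indexing the $t$ largest entries of $|z|$. It shows that at least $g_jt$ labels $b\in\cL_j$ satisfy
\[
 u_b+v_b\ge\|z_{B_b}\|_\infty\ge z_t^* .
\]
By Markov's inequality, at most $g_jt/2$ labels of the layer have $v_b>2V_j/(g_jt)$; if $V_j=0$, there are none. Hence at least $g_jt/2$ labels, and so at least $\lceil g_jt/2\rceil$ labels, satisfy $u_b\ge z_t^*-2V_j/(g_jt)$. In other words,
\begin{equation}\label{eq:split}
 z_t^*\le a_t+d_t,\qquad\text{where}\quad a_t=f_j(g_jt/2),\quad d_t=\frac{2V_j}{g_jt}.
\end{equation}
The ranges $[t_{j-1},t_j)$ partition $[k]$, so this defines vectors $a,d\in\R_+^k$.

Since $f_j^2$ is non-increasing, its right-endpoint Riemann sum with step $g_j/2$ is at most its integral. Therefore
\[
 \|a\|_2^2\le\sum_{j=1}^r\sum_{t\ge1}f_j(g_jt/2)^2\le\sum_{j=1}^r\frac{2U_j}{g_j}=\sum_bp_bu_b^2 .
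\]
For every integer $s\ge1$ we have $\sum_{t\ge s}t^{-2}\le s^{-2}+s^{-1}\le2/s$. By the triangle inequality over the layers,
\[
 \|d\|_2\le\sum_{j=1}^r\frac{2V_j}{g_j}\sqrt{\frac2{t_{j-1}}}
 \le\frac1{\sqrt k}\sum_{j=1}^r\frac{3\tau_j}{g_j}V_j=\frac1{\sqrt k}\sum_bq_bv_b .
\]
By \eqref{eq:split}, $\|z\|_{k,2}\le\|a\|_2+\|d\|_2$, which proves \eqref{eq:cover}. \qed

\subsection{Proof of Lemma~\ref{lem:incoherent}}\label{app:incoherent}

Note that $L\ge\ln n$. With random signs, Hoeffding's inequality shows that a given pair of columns violates the bound with probability at most $2e^{-M\delta^2/2}\le2n^{-4}$. There are fewer than $n^2/2$ pairs, which proves the second statement.

For the first, we use the method of conditional expectations \cite{AS}. Let $H$ consist of the first $n$ columns of the Sylvester--Hadamard matrix of order $2^L$, and let $\vartheta=\delta/2$. To a sequence $\rho^1,\dots,\rho^s$ of rows of $H$, with repetitions allowed, assign the potential
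\[
 \Psi=\sum_{i<l}\ \sum_{\zeta=\pm1}\ \prod_{a=1}^s\big(1+\zeta\vartheta\rho_i^a\rho_l^a\big).
\]
The empty sequence has $\Psi<n^2$. The columns of $H$ are orthogonal, so appending a uniformly random row leaves $\Psi$ unchanged in expectation. By trying all $2^L<2n$ rows, we can append one that does not increase $\Psi$. After $M$ steps, each of the products is positive and less than $n^2$. Since $\ln(1+\xi)\ge\xi-\xi^2$ for $|\xi|\le1/2$, it follows that
\[
 \vartheta\Big|\sum_{a=1}^M\rho_i^a\rho_l^a\Big|-\vartheta^2M\le2\ln n\qquad(i\ne l).
\]
The matrix with rows $\rho^a/\sqrt M$ therefore has coherence at most $\delta/2+4\ln n/(\delta M)\le\delta$. \qed

\begin{thebibliography}{99}\small

\bibitem{AS} N.~Alon and J.~H.~Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.

\bibitem{EZ} I.~Barouch Essayag and A.~L.~Zabokritskiy (Yohananov), \emph{Faster deterministic all-pairs shortest paths with real edge weights}, arXiv:2611.17215, 2026.

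\bibitem{BGIKS} R.~Berinde, A.~C.~Gilbert, P.~Indyk, H.~Karloff, and M.~J.~Strauss, \emph{Combining geometry and combinatorics: A unified approach to sparse signal recovery}, in Proc. 46th Allerton Conference, 2008.

\bibitem{Bh} V.~Bhattiprolu, \emph{Inapproximability of $\ell_1\to\ell_2$ subspace distortion}, arXiv:2611.22531, 2026.

\bibitem{BRT} P.~J.~Bickel, Y.~Ritov, and A.~B.~Tsybakov, \emph{Simultaneous analysis of Lasso and Dantzig selector}, Ann. Statist., 37 (2009), pp.~1705--1732.

\bibitem{BDFKK} J.~Bourgain, S.~Dilworth, K.~Ford, S.~Konyagin, and D.~Kutzarova, \emph{Explicit constructions of RIP matrices and related problems}, Duke Math. J., 159 (2011), pp.~145--185.

\bibitem{CT} E.~Cand\`es and T.~Tao, \emph{The Dantzig selector: Statistical estimation when $p$ is much larger than $n$}, Ann. Statist., 35 (2007), pp.~2313--2351.

\bibitem{CDS} S.~S.~Chen, D.~L.~Donoho, and M.~A.~Saunders, \emph{Atomic decomposition by basis pursuit}, SIAM J. Sci. Comput., 20 (1998), pp.~33--61.

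\bibitem{AE} A.~d'Aspremont and L.~El Ghaoui, \emph{Testing the nullspace property using semidefinite programming}, Math. Program., 127 (2011), pp.~123--144.

\bibitem{dC} Y.~de Castro, \emph{Optimal designs for Lasso and Dantzig selector using expander codes}, arXiv:1010.2457.

\bibitem{DKWB} Y.~Ding, D.~Kunisky, A.~S.~Wein, and A.~S.~Bandeira, \emph{The average-case time complexity of certifying the restricted isometry property}, arXiv:2005.11270.

\bibitem{FR} S.~Foucart and H.~Rauhut, \emph{A Mathematical Introduction to Compressive Sensing}, Birkh\"auser, 2013.

\bibitem{GG} A.~Yu.~Garnaev and E.~D.~Gluskin, \emph{The widths of a Euclidean ball}, Dokl. Akad. Nauk SSSR, 277 (1984), pp.~1048--1052.

\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver, \emph{Geometric Algorithms and Combinatorial Optimization}, Springer, 1988.

\bibitem{GLR} V.~Guruswami, J.~R.~Lee, and A.~Razborov, \emph{Almost Euclidean subspaces of $\ell_1^N$ via expander codes}, Combinatorica, 30 (2010), pp.~47--68.

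\bibitem{GUV} V.~Guruswami, C.~Umans, and S.~Vadhan, \emph{Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes}, J. ACM, 56 (2009), Article 20.

\bibitem{In02} P.~Indyk, \emph{Explicit constructions of selectors and related combinatorial structures, with applications}, in Proc. 13th ACM-SIAM Symposium on Discrete Algorithms, 2002.

\bibitem{In07} P.~Indyk, \emph{Uncertainty principles, extractors, and explicit embeddings of $\ell_2$ into $\ell_1$}, in Proc. 39th ACM Symposium on Theory of Computing, 2007.

\bibitem{JN} A.~Juditsky and A.~Nemirovski, \emph{On verifiable sufficient conditions for sparse signal recovery via $\ell_1$ minimization}, Math. Program., 127 (2011), pp.~57--88.

\bibitem{Ka} B.~S.~Kashin, \emph{The widths of certain finite-dimensional sets and classes of smooth functions}, Izv. Akad. Nauk SSSR Ser. Mat., 41 (1977), pp.~334--351.

\bibitem{KM} C.~K\"ummerle and D.~G.~Mixon, \emph{Explicit restricted isometries with $k=m^{2/3-o(1)}$}, arXiv:2611.14475, 2026.

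\bibitem{TUZ} A.~Ta-Shma, C.~Umans, and D.~Zuckerman, \emph{Lossless condensers, unbalanced expanders, and extractors}, Combinatorica, 27 (2007), pp.~213--240.

\bibitem{TNcmsv} G.~Tang and A.~Nehorai, \emph{Performance analysis of sparse recovery based on constrained minimal singular values}, IEEE Trans. Signal Process., 59 (2011), pp.~5734--5745.

\bibitem{TN} G.~Tang and A.~Nehorai, \emph{Verifiable and computable performance analysis of sparsity recovery}, arXiv:1102.4868, 2011.

\bibitem{Tanner} R.~M.~Tanner, \emph{A recursive approach to low complexity codes}, IEEE Trans. Inform. Theory, 27 (1981), pp.~533--547.

\bibitem{Ti} R.~Tibshirani, \emph{Regression shrinkage and selection via the lasso}, J. Roy. Statist. Soc. Ser. B, 58 (1996), pp.~267--288.

\end{thebibliography}
\end{document}
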